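\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\R}{\mathbb R}
\newcommand{\Vac}{\mathcal M_{\mathrm{vac}}}
\newcommand{\Dec}{\mathcal M_{\mathrm{DEC}}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[The Space of Asymptotically Flat Initial Data]{On the Homotopy Type of the Space of Asymptotically Flat Solutions of the Constraint Equations}
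\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marques, Hirsch-Lesourd and Carlotto-Li have shown that various spaces of time-symmetric or maximal asymptotically flat initial data sets are path connected or contractible. We remove the maximality assumption and determine the homotopy type of the space of all asymptotically flat vacuum data with marginally outer trapped boundary, on every orientable $3$-manifold. It has $2^m$ components, where $m$ is the number of closed aspherical prime summands, and each component is contractible. In particular it is contractible for $\R^3$ and for $\R^3\setminus B^3$. The same holds for data satisfying the dominant energy condition. The main step turns Jang's reduction into a deformation which preserves that condition.
\end{abstract}

\maketitle

\section{Introduction}
An initial data set on a $3$-manifold $M$ consists of a metric $g$ and a symmetric $2$-tensor $k$. Its energy density, momentum density and boundary expansion are
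\begin{equation}
\mu=\tfrac12\big(R_g+(\tr k)^2-|k|^2\big),\quad J=\dv\big(k-(\tr k)g\big),\quad \theta=H+\tr_{\partial M}k,
\end{equation}
where $H=\dv_{\partial M}\nu$ and the unit normal $\nu$ points into $M$. The data are \emph{vacuum} if $\mu=0$ and $J=0$, satisfy the \emph{dominant energy condition} if $\mu\ge|J|$, and are \emph{maximal} if $\tr k=0$. The boundary is \emph{marginally outer trapped} if $\theta=0$.

After earlier work of Smith-Weinstein \cite{SW}, Marques \cite{Mar} proved that the asymptotically flat maximal vacuum data on $\R^3$ form a path connected space. Hirsch-Lesourd then allowed a horizon.

\begin{thm}[Hirsch-Lesourd \cite{HL}]\label{thmHL}
On $\R^3\setminus B^3$, the asymptotically flat metrics with $R=0$ and $H=0$ form a path connected space. So do the asymptotically flat maximal vacuum data with $\theta=0$ and $H\le0$.
\end{thm}

Building on Bamler-Kleiner \cite{BK}, Carlotto-Li strengthened this to contractibility.

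\begin{thm}[Carlotto-Li \cite{CL}]\label{thmCL}
Let $M$ be the complement in $\R^3$ of finitely many standard handlebodies lying in disjoint balls. The corresponding spaces of asymptotically flat metrics and of maximal vacuum data on $M$ are contractible.
\end{thm}

Maximality is essential to these arguments, since it forces $R_g\ge0$ and makes the conformal method available. To our knowledge it was not known whether the full solution space is connected, even on $\R^3$. We determine its homotopy type, with no condition on $\tr k$ or on the sign of $H$. Let $\Vac$ be the space of asymptotically flat vacuum data with $\theta=0$, and $\Dec$ the space of asymptotically flat data with $\mu\ge|J|$ and $\theta\le0$; see Definition \ref{spaces}.

\begin{thm}\label{main}
Let $M$ be a connected orientable $3$-manifold with compact, possibly empty boundary and a finite, nonzero number of ends, all Euclidean. Let $m$ be the number of closed aspherical summands in its prime decomposition. Then
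\begin{enumerate}[(i)]
\item the inclusion $\Vac\subset\Dec$ is a homotopy equivalence,
\item both spaces have exactly $2^m$ path components, and every component is contractible.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $M$ be $\R^3$, or the complement of any bounded smooth open set in $\R^3$, assumed connected. Then $\Vac$ and $\Dec$ are contractible.
\end{cor}

\begin{rk}
In particular, every vacuum data set on $\R^3\setminus B^3$ with marginally outer trapped boundary can be deformed through such data to the Schwarzschild exterior. Connectedness is proposed in \cite{HL} as a test of the Final State Conjecture, and this test is now passed without a gauge condition.
\end{rk}

\begin{rk}
The components are labelled by subsets $S$ of the aspherical summands. The component of $\Dec$ with label $S$ contains data in which the summands in $S$ expand rapidly and the others contract rapidly.
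\end{rk}

To prove Theorem \ref{main}, we first deform a family in $\Dec$ to \emph{umbilic} data $(g,hg)$. The deformation is explicit in terms of a solution of a regularized Jang equation and a solution of one linear equation. Next we separate the expanding region $h>0$ from the contracting region $h<0$ by cylindrical necks. The theorem of Bamler-Kleiner then reduces the problem to one about systems of spheres in $M$. Finally we return to vacuum by replacing the matter with gravitational waves of high frequency.

\begin{rk}
For closed manifolds, Gl\"ockle \cite{Gl} showed that the space of data with $\mu>|J|$ is disconnected when the manifold is enlargeable and spin. Gicquaud-Gl\"ockle \cite{GG} found nontrivial homotopy groups in spaces of vacuum data in dimensions at least six. They ask whether the vacuum and dominant energy spaces of a closed $3$-manifold of positive scalar curvature are contractible. Theorem \ref{main} answers the asymptotically flat version of this question. We do not treat closed manifolds, and our Sobolev exponent is $p>3$, whereas \cite{HL} also allows smaller $p$.
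\end{rk}

\section{Definitions and Conventions}
Throughout, $M$ is as in Theorem \ref{main}. Fix a smooth metric $g_E$ which is Euclidean on the ends, with connection $\partial$, and a smooth function $r\ge1$ which equals $|x|$ far out on the ends. The norm of $W^{\ell,p}_\rho$ is $\sum_{j\le \ell}\|r^{-\rho-3/p+j}\partial^ju\|_{L^p}$. We fix
\[
\ell\ge2,\qquad 3<p<\infty,\qquad -1<\rho<0.
\]
Let $\mathcal X$ be the space of data with $g-g_E\in W^{\ell,p}_\rho$ and $k\in W^{\ell-1,p}_{\rho-1}$. Put $\hat J=g^{-1/2}J$, the square root being taken relative to $g_E$, so that $|\hat J|_{g_E}=|J|_g$. The map
\[
\Phi=(\mu,\hat J,\theta):\mathcal X\to\mathcal Y=W^{\ell-2,p}_{\rho-2}\times W^{\ell-2,p}_{\rho-2}\times W^{\ell-1-\frac1p,p}(\partial M)
\]
is smooth.

\begin{defn}\label{spaces}
We set $\Vac=\Phi^{-1}(0)$ and $\Dec=\Phi^{-1}(\mathcal K)$, where $\mathcal K\subset \mathcal Y$ is the convex cone $\{\mu\ge|\hat J|_{g_E},\ \theta\le0\}$. Both carry the topology of $\mathcal X$.
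\end{defn}

A \emph{family} is a continuous map $z\mapsto x_z$ defined on a compact polyhedron $Z$. It is \emph{smooth} if it is also continuous into $C^\infty_{\mathrm{loc}}$. We usually suppress $z$, and all constants are uniform in $z$. Decay estimates for smooth objects include all derivatives. For umbilic data $(g,hg)$, the conditions $\mu>|J|$ and $\theta<0$ read
\begin{equation}\label{umb}
R_g+6h^2>4|dh|,\qquad H+2h<0.
\end{equation}

A \emph{domain} is a compact $3$-dimensional submanifold $\Omega$ of the interior of $M$ which is bounded by spheres. It may be empty or disconnected. Capping off with balls gives a closed manifold $\hat\Omega$. By the Kneser-Milnor theorem there are disjoint connected domains $K_1,\dots,K_m$, each bounded by one sphere, such that the $\hat K_i$ are aspherical and irreducible and the rest of $M$ has no closed aspherical summand.

We abbreviate positive scalar curvature to PSC, and use the following results.

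\begin{thm}\label{known}
Let $X$ be a closed orientable $3$-manifold.
\begin{enumerate}[(i)]
\item $X$ admits a PSC metric if and only if it has no aspherical prime summand \cite{GL,Pe}.
\item In that case the space of PSC metrics on $X$ is contractible \cite{BK}.
\item The inclusion of the subspace of PSC metrics which equal a given torpedo metric on finitely many given disjoint balls is a weak homotopy equivalence (Chernysh; see \cite[Theorem 1.2]{EF}).
\end{enumerate}
\end{thm}
Here a torpedo is a standard rotationally symmetric PSC cap ending in a round cylinder, which may have any length.

\section{Jang's Reduction with the Momentum Constraint}\label{secJang}
Schoen-Yau \cite{SY} showed that if $f$ solves Jang's equation and $\mu\ge|J|$, then $\bar g=g+df^2$ is conformal to a metric of nonnegative scalar curvature. Their argument uses only one of the inequalities $\mu+J(\beta)\ge0$, $|\beta|\le1$, and does not provide a path of initial data. We need all of these inequalities along a path. To obtain them we regard $M$ as a graph in a static spacetime, as Bray-Khuri \cite{BrK} do, and couple the static potential to the conformal factor. Combined graph and conformal deformations have also been used for the Penrose inequality in \cite{OA}.

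In this section all norms, traces and derivatives refer to a metric $\bar g$, unless marked otherwise. Let $f$ and $\sigma>0$ be functions, and put
\[
V=\nabla f,\qquad v=|V|,\qquad s=\sigma^2,\qquad y=\nabla\log\sigma .
\]
Assume $\sigma v<1$. The graph $\{t=f\}$ in the spacetime $\mathbf g=-\sigma\,dt^2+\sigma^{-1}\bar g$ is then spacelike, with metric $g_\sigma=\sigma^{-1}\bar g-\sigma\,df^2$, future normal $n$ and second fundamental form $\mathrm{II}=\nabla^{\mathbf g}n$. For a symmetric contravariant $2$-tensor $P$, define the data set $[f,\sigma,P]=(g_\sigma,k)$ by
\[
\pi\,\dvol_{g_\sigma}=\sigma P\,\dvol_{\bar g},\qquad \pi=(k-\mathrm{II})-\tr_{g_\sigma}(k-\mathrm{II})\,g_\sigma,
\]
where the indices of $\pi$ are raised with $g_\sigma$. Given $f$, every data set $(g,k)$ equals $[f,1,P]$ for $\bar g=g+df^2$ and a unique $P$.

For $b\in TM$, split $\partial_t+b=Nn+\beta$ with $\beta$ tangent to the graph, and set
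\[
\kappa=1-\ip Vb,\qquad \cH_{\sigma,P}(b)=\big(N\mu+J(\beta)\big)\dvol_{g_\sigma}/\dvol_{\bar g}.
\]
With $N_0=\sigma^{1/2}(1-sv^2)^{-1/2}$ we have
\begin{equation}\label{lapse}
n=N_0(\sigma^{-1}\partial_t+\sigma V),\qquad N=N_0\kappa,\qquad N_0\dvol_{g_\sigma}=\sigma^{-1}\dvol_{\bar g}.
\end{equation}
The vector $\partial_t+b$ is causal exactly when $|b|\le\sigma$. Hence
\begin{equation}\label{dual}
\mu-|J|_{g_\sigma}=\min_{|b|\le\sigma}\ \sigma\kappa^{-1}\cH_{\sigma,P}(b).
\end{equation}
At a given point we use an orthonormal frame with $V=ve_1$. We write $P_1=P(e_1)$, and $P^\circ$ for the trace free part of the restriction of $P$ to $e_1^\perp$.

\begin{lem}\label{identity}
Let $\bar G$ be the Einstein tensor of $\bar g$. Then
\begin{align*}
\cH_{\sigma,P}(b)={}&\tfrac12R_{\bar g}+\bar G(V,b)+\dv\big(y-sP(V)\big)+\ip{\dv P}b-\tfrac\kappa4|y|^2\\
&+\tfrac12\ip yb\big(\tr P+sP(V,V)-\ip yV\big)-\tfrac{\kappa s}2\mathcal Q_s(P),
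\end{align*}
where
\[
\mathcal Q_s(P)=\tfrac12(1-sv^2)P_{11}^2-P_{11}(P_{22}+P_{33})+2(P_{12}^2+P_{13}^2)+\frac{|P^\circ|^2}{1-sv^2}.
\]
\end{lem}
\begin{proof}
We sort the terms by their degree in $P$. By the Gauss and Codazzi equations, the part of $N\mu+J(\beta)$ of degree zero is $\mathbf G(n,\partial_t+b)$. The Einstein tensor of $\mathbf g$ has $\mathbf G_{ti}=0$ and
\[
\mathbf G_{tt}=s\big(\tfrac12R_{\bar g}+\dv y-\tfrac14|y|^2\big),\qquad \mathbf G_{ij}=\bar G_{ij}-\tfrac12y_iy_j+\tfrac14|y|^2\bar g_{ij}.
\]
By \eqref{lapse} its contribution is $s^{-1}\mathbf G_{tt}+\mathbf G(V,b)$, which gives the terms without $P$.

Extend $b$ to a vector field independent of $t$. The part of degree one is
\[
-N\,\mathrm{II}\cdot\pi+(\dv_{g_\sigma}\pi)(\beta^\flat)=-\tfrac12\pi\cdot\mathcal L_{\partial_t+b}\,\mathbf g+\dv_{g_\sigma}(\pi(\beta^\flat)).
\]
On the graph, $\beta^\flat=-\sigma\,df+\sigma^{-1}\ip b\cdot$ and
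\[
\mathcal L_{\partial_t+b}\,\mathbf g=\sigma^{-1}\mathcal L_b\bar g-\ip yb(\sigma\,df^2+\sigma^{-1}\bar g).
\]
So this part contributes $\frac12\ip yb(\tr P+sP(V,V))-\dv(sP(V))+\ip{\dv P}b$.

The part of degree two is $-\frac N2\big(|\pi|_{g_\sigma}^2-\frac12(\tr_{g_\sigma}\pi)^2\big)$. As an endomorphism, $\pi=\sigma N_0P\operatorname{diag}(1-sv^2,1,1)$. So the bracket equals $\sigma^3\mathcal Q_s(P)$, and \eqref{lapse} gives the last term.
\end{proof}

\begin{cor}\label{compare}
Let $v<1$ and $|b|\le\sigma\le1$, and let $\Gamma$ be a function. Put
\[
c=\tfrac14\big(\tr P+P(V,V)\big),\qquad \xi=(1-s)P_1-s\Gamma e_1.
\]
Then $\mathcal D=\cH_{\sigma,P+\Gamma\bar g^{-1}}(b)-\cH_{1,P}(b)$ satisfies
\begin{equation}\label{D}
\begin{aligned}
\mathcal D\ge{}&\dv(y+v\xi)+b(\Gamma)-\tfrac\kappa4|y|^2+\tfrac12\ip yb\big(4c+3\Gamma-vy_1-v^2\xi_1\big)\\
&+\tfrac\kappa4\Big(v^2\xi_1^2+(1-s)\big(4|P_1|^2-P_{11}^2-8cP_{11}\big)+8sc\Gamma+3s\Gamma^2\Big).
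\end{aligned}
\end{equation}
\end{cor}
\begin{proof}
We have $P_{22}+P_{33}=4c-(1+v^2)P_{11}$, and therefore
\[
\mathcal Q_s(P+\Gamma\bar g^{-1})=\mathcal Q_s(P)+\Gamma\big((1-s)v^2P_{11}-4c\big)-\tfrac12(3+sv^2)\Gamma^2.
\]
Insert this in Lemma \ref{identity}. The difference of the two sides of \eqref{D} is $\frac\kappa2\big(\frac1{1-v^2}-\frac s{1-sv^2}\big)|P^\circ|^2\ge0$.
\end{proof}

The curvature of $\bar g$ has cancelled. We will prescribe the divergence in \eqref{D} by solving an equation for $\sigma$. What remains is the following quadratic form.

\begin{lem}\label{algebra}
Let $0\le v\le1$, $\Gamma\in\R$ and $b,y,\xi\in\R^3$ with $|b|^2\le s<1$. With $\kappa=1-vb_1$ and $Y=y+v\xi$, the quantity
\begin{align*}
E={}&2\ip yY-\tfrac\kappa4|y|^2-\tfrac12\ip yb(vY_1+\Gamma)\\
&+\frac\kappa4\Big(v^2\xi_1^2+\frac{4|\xi|^2-\xi_1^2-2s\xi_1\Gamma+3s\Gamma^2}{1-s}\Big)
\end{align*}
is nonnegative.
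\end{lem}
\begin{proof}
By continuity we may assume $v>0$ and $b\neq0$. In the variables $(\xi',b',\Gamma',s')=(v\xi,vb,\Gamma/v,sv^2)$, the number $v$ appears only in the fraction, which becomes
\[
\frac{4|\xi'|^2-\xi_1'^2-2s'\xi_1'\Gamma'+3s'^2\Gamma'^2}{v^2-s'}+3s'\Gamma'^2 .
\]
This is nonincreasing in $v$, so we may assume $v=1$. The fraction then equals
\[
\frac{4|\xi|^2-\xi_1^2-2\xi_1\Gamma+3\Gamma^2}{1-s}+2\xi_1\Gamma-3\Gamma^2,
\]
which is nondecreasing in $s$, so we may assume $s=|b|^2$. With $\lambda=(1-s)/\kappa\in(0,2)$ we now have
\begin{align*}
E={}&(2-\tfrac\kappa4)|y|^2+2\ip y\xi-\tfrac12\ip yb(y_1+\xi_1+\Gamma)\\
&+\lambda^{-1}\big(|\xi|^2+s\Gamma^2-\tfrac s4(\xi_1+\Gamma)^2\big).
\end{align*}
Put $\alpha=\sqrt s\,y_1$, $\beta=\ip yb/\sqrt s$ and $\omega=\sqrt s(\xi_1+\lambda y_1+\Gamma)$. Complete the square in $\xi$, use $|\xi+\lambda y|^2+s\Gamma^2\ge\omega^2/2$, and then minimize over $\omega$. With $e=2-\lambda$ this gives
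\begin{align*}
E&\ge(e-\tfrac\kappa4)|y|^2+\tfrac{\lambda-1}2\alpha\beta-\tfrac\lambda4\alpha^2+\tfrac12\omega(\alpha-\beta)+\tfrac1{4\lambda}\omega^2\\
&\ge(e-\tfrac\kappa4)|y|^2-\tfrac e4\alpha\beta-\tfrac\lambda2(\alpha-\beta)(\alpha-\tfrac12\beta).
\end{align*}
Since $e=|e_1-b|^2/\kappa$, we have $\kappa\le|e_1-b|\le e$. By Cauchy-Schwarz, $|\alpha\beta|\le|y|^2$, $|\alpha-\beta|\le|e_1-b||y|\le e|y|$, and
\[
\lambda^2(\alpha-\tfrac12\beta)^2\le\lambda^2(s-b_1+\tfrac14)|y|^2=\lambda^2\big(\tfrac14+\kappa(1-\lambda)\big)|y|^2\le|y|^2 .
\]
The last step is clear for $\lambda\ge1$, and for $\lambda\le1$ it follows from $\kappa\le2$ and $\lambda^2(1-\lambda)\le\frac4{27}$. Thus $E\ge(e-\frac e4-\frac e4-\frac e2)|y|^2=0$.
\end{proof}

\section{Proof}
The proof of Theorem \ref{main} has five steps.
\begin{enumerate}
\item \textbf{Perturbation}. Lemma \ref{standard} makes a family in $\Dec$ smooth, with strict inequalities and a standard form at infinity.
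\item \textbf{Straightening}. Proposition \ref{straight} deforms it to umbilic data.
\item \textbf{Separation}. Proposition \ref{separate} inserts necks between the expanding and contracting regions.
\item \textbf{Contraction}. Proposition \ref{decthm} finds the weak homotopy type of $\Dec$.
\item \textbf{Oscillation}. Proposition \ref{hprinciple} compares $\Dec$ with $\Vac$.
\end{enumerate}

\subsection{Perturbation}
The methods of this subsection go back to Corvino-Schoen \cite{CS} and Bartnik \cite{Ba2}. The use of $\hat J$ is a variant of an idea of Corvino-Huang \cite{CH}. Norms here are those with $\ell=2$.

For $x=(g,k)$, a function $w\in W^{2,p}_\rho$ and a one-form $\alpha\in W^{2,p}_\rho$ vanishing on $\partial M$, put
\[
x^{w,\alpha}=\big(e^{2w}g,\,e^w(k+D\alpha)\big),\qquad (D\alpha)_{ij}=\partial_i\alpha_j+\partial_j\alpha_i-\tfrac12(g^{ab}\partial_a\alpha_b)g_{ij}.
\]
Let $\mathbf e(w)=\operatorname{diag}(e^{2w},e^{2w},e^w)$. For $\eta\in\mathcal Y$ and a variation $\dot x$ of the data, define
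\begin{equation}\label{F}
\begin{aligned}
F_{x,\eta}(w,\alpha,\dot x)&=\mathbf e(w)\big(\Phi((x+\dot x)^{w,\alpha})-\eta\big)\\
&=\Phi(x+\dot x)-\mathbf e(w)\eta+\mathcal N_{x+\dot x}(w,\alpha).
\end{aligned}
\end{equation}
By the conformal transformation laws, the three components of $\mathcal N_x(w,\alpha)$ are
\begin{equation}\label{N}
\begin{gathered}
-2\Delta w-|dw|^2+k*D\alpha+D\alpha*D\alpha,\\
g^{-1/2}\big(\dv(D\alpha-(\tr D\alpha)g)+2(k+D\alpha)(\nabla w)\big),\\
2\partial_\nu w+\tr_{\partial M}D\alpha,
\end{gathered}
\end{equation}
where $*$ denotes a contraction using $g$. The divergence has principal part $\Delta\alpha$. Note that $\mathcal N_x$ involves only $g$, $\partial g$ and $k$.

\begin{lem}\label{onto}
Let $x\in\mathcal X$ and $\eta\in\mathcal Y$ be families. There is a finite dimensional space of smooth variations $\dot x$, compactly supported in the interior, for which $L=DF_{x,\eta}(0)$ has a right inverse $Q$ depending continuously on $z$. If $x$ and $\eta$ are smooth, the variations can be supported in $\{r>R\}$ for any given $R$.
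\end{lem}
\begin{proof}
By compactness and a partition of unity it suffices to treat one $z$. On pairs $(w,\alpha)$, the operator $L$ is a compact perturbation of a triangular system of Neumann and Dirichlet Laplacians, so it is Fredholm \cite{Ba1,Max}. We must show that a functional $(N,\beta,\chi)$ vanishes if it annihilates this range and $D\Phi(\dot x)$ for all permitted $\dot x$.

The pair $\Xi=(N,\beta)\in L^{p'}_{-1-\rho}$ solves the adjoint elliptic system, so it lies in $W^{2,p}_{-1-\rho}$ away from $\partial M$. Where variations are permitted it also solves $D\Phi^*\Xi=0$. Viewing $\beta$ as the vector field paired with $J$, this says that $\mathcal L_\beta g=-2Nk$, and it expresses $\nabla^2N$ by lower order terms. Differentiating the first equation as for Killing fields gives
\begin{equation}\label{kid}
|\partial^2\Xi|\le a_1|\partial\Xi|+a_0|\Xi|,\qquad a_1\le Cr^{\rho-1},\quad a_0\in L^p_{\rho-2}.
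\end{equation}
On $\{r>R'\}$, Hardy's inequality bounds the $W^{2,p}_{-1-\rho}$ norm of $\Xi$ by the $L^p_{-3-\rho}$ norm of $\partial^2\Xi$. By \eqref{kid} and Sobolev embedding, the second norm is $o(1)$ times the first as $R'\to\infty$. So $\Xi=0$ near infinity.

In the smooth case, unique continuation for the adjoint system \cite{Ar} gives $\Xi\equiv0$. In the general case \eqref{kid} holds everywhere. The gradient of $\log(|\Xi|+|\partial\Xi|+\delta)$ is then bounded in $L^p_{\mathrm{loc}}$ as $\delta\to0$, and Morrey's inequality gives $\Xi\equiv0$. Finally $\chi=0$, because $\partial_\nu w$ is arbitrary.
\end{proof}

\begin{lem}\label{correct}
Let $x$ be a family in $\mathcal X$, and let $x'\in\mathcal X$ and $\eta\in\mathcal Y$ be families sufficiently close to $x$ and $\Phi(x)$. There is a homotopy
\[
x_t=\big((1-t)x+tx'+\dot x_t\big)^{w_t,\alpha_t}
\]
in $\mathcal X$ with $x_0=x$ and $\Phi(x_t)=(1-t)\Phi(x)+t\eta$. It tends to the constant homotopy as $(x',\eta)\to(x,\Phi(x))$. If $x'$ and $\eta$ are smooth, then so is $x_1$.
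\end{lem}
\begin{proof}
Apply Lemma \ref{onto} to $(x,\Phi(x))$, and the implicit function theorem to $F\circ Q$. By \eqref{N}, $(w_t,\alpha_t)$ solves a semilinear elliptic boundary value problem. Elliptic regularity gives continuity in $W^{\ell,p}_\rho$ and the last assertion.
\end{proof}

A family in $\mathcal K$ can be approximated by smooth, compactly supported families in $\mathcal K$, by cutting off and mollifying in local $g_E$-orthonormal frames. These operations are linear and act separately on $(\mu,\hat J)$ and on $\theta$. If $\Phi(x)$ and $\eta$ lie in $\mathcal K$, the homotopy of Lemma \ref{correct} stays in $\Dec$.

Fix $q,q'$ with $-\rho<q<q'<\min(1,2q)$. A smooth family is \emph{standard} if $\mu>|J|$, $\theta<0$, and for some $R_0,\epsilon>0$
\[
(g,k)=(U^4g_E,0),\qquad U=1+\epsilon r^{-q},\qquad\text{on }\{r\ge R_0\}.
\]

\begin{lem}\label{standard}
Every family in $\Dec$ is homotopic in $\Dec$ to a standard family, by an arbitrarily small homotopy.
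\end{lem}
\begin{proof}
In Lemma \ref{correct}, let $x'$ be smooth and equal to $(g_E,0)$ near infinity. Let $\eta$ be a smooth compactly supported approximation of $\Phi(x)$ in $\mathcal K$, plus $\delta(r^{-2-q},0,-1)$. For large $r$, the pair $(w,\alpha)=(w_1,\alpha_1)$ solves the Euclidean equations
\[
-2\Delta w=\delta e^{2w}r^{-2-q}+O(|\partial w|^2+|\partial\alpha|^2),\qquad \Delta\alpha=O(|\partial w||\partial\alpha|).
\]
Put $\epsilon=\delta/(4q(1-q))$. If $w$ and $\alpha$ are $O(r^{-a})$ with $0<a\le q$, it follows that $w-2\epsilon r^{-q}$ and $\alpha$ are $O(r^{-a'})$ for all $a'<\min(1,2a)$. Iterating from $a=-\rho$ gives $g=U^4g_E+O(r^{-q'})$ and $k=O(r^{-1-q'})$. Cut off these errors at a large radius. This changes $\mu$ and $J$ by $O(r^{-2-q'})$, which is dominated by $\mu\sim\delta r^{-2-q}$.
\end{proof}

\subsection{Straightening}
Fix a standard family $(g,k)$, with $R_0$ so large that the spheres $r\ge R_0$ are strictly mean convex. Choose constants
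\[
0<\epsilon_0\le\min_{r\le R_0}(\mu-|J|),\quad c_0>2\sup|k|,\quad \Lambda\ge\max\Big(\Lambda_0,\frac{8\sup|k|^2}{\epsilon_0}\Big),\quad \tau=\frac{\epsilon_0}{24\Lambda},
\]
where $\Lambda_0\ge2$ is an absolute constant determined below. For a large number $B$, let $\zeta$ be a smooth, odd, unbounded function with $0\le\zeta'\le1$ which vanishes exactly on $[-B,B]$. Choose $f_0>B$ with $\tau\zeta(f_0)=c_0$. For a function $f$ put
\[
\bar g=g+df^2,\qquad W=(1+|df|_g^2)^{1/2},\qquad \cJ(f)=\bar g^{ij}(\nabla^g_{ij}f-Wk_{ij}).
\]
Thus $\cJ(f)/W$ is the mean curvature of the graph of $f$ in $(M\times\R,g+dt^2)$ minus the trace of $k$ on it, and $\cJ(f)=0$ is Jang's equation. We use a variant of the capillary regularization of \cite{SY}. The barriers and the gradient estimate are of a familiar kind; compare \cite{AM,Ei}.

\begin{lem}\label{jang}
For all large $B$ there is a smooth family $f$ with
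\[
\cJ(f)=2\tau\zeta(f),\qquad f|_{\partial M}=f_0,\qquad |f|\le f_0,\qquad f=O(r^{-1}).
\]
There are $d_0,F_0>0$, independent of $B$, such that $f\ge0$ within distance $d_0$ of $\partial M$ and $|f|\le F_0$ on $\{r\ge R_0\}$.
\end{lem}
\begin{proof}
On $\{r\le R\}$, with $R$ large, consider for $a\in[0,1]$ the problem
\[
\cJ(f)=2a\tau\zeta(f)-(1-a)\tr k,\qquad f|_{\partial M}=f_0,\qquad f|_{r=R}=(1-a)f_0 .
\]
For $a=0$ the unique solution is $f\equiv f_0$. The linearization is invertible because $\zeta'\ge0$. For $a>0$, evaluating at an interior extremum gives $|f|\le f_0$, and hence $|\cJ(f)|\le3c_0$.

Let $d$ be the distance to $\partial M$, and choose $d_0$ so that the level sets of $d$ have expansion $\theta_d<0$ for $d\le2d_0$. We have $\cJ(f_0-\lambda d)=-\lambda\theta_d+O(1)$ as $\lambda\to\infty$. For $\lambda=f_0/d_0$ and large $B$ this exceeds $3c_0$. By comparison, $f_0-\lambda d\le f\le f_0$ for $d\le 2d_0$. In the same way, steep linear functions of the distance are upper and lower barriers at the mean convex boundary $r=R$. So $W$ is bounded on the boundary.

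The graph has bounded mean curvature $H_f=\tr_{\bar g}k+\cJ(f)\Theta$, where $\Theta=1/W$ is the vertical component of its unit normal $\nu_f$. Along $\bar\nabla f=\partial_t-\Theta\nu_f$, tensors independent of $t$ have derivative $O(\Theta)$, and $\nu_f$ has derivative $\bar\nabla\Theta$. Thus $|\ip{\bar\nabla H_f}{\bar\nabla f}|\le C(\Theta+|\bar\nabla\Theta|)$. The Jacobi equation for $\Theta$ now gives $\bar\Delta\Theta\le C(\Theta+|\bar\nabla\Theta|)$, so
\[
\bar\Delta\log W\ge\tfrac12|\bar\nabla\log W|^2-C.
\]
Also $|\bar\Delta f|\le C$. At an interior maximum of $\log W+\lambda f$ we obtain $\lambda^2(1-W^{-2})\le C(1+\lambda)$, which bounds $W$ there if $\lambda$ is large. So $W$ is bounded, and the continuity method \cite[Chapters 13 and 17]{GT} yields a solution for $a=1$.

On each end $\{r\ge R_0\}$ there is a positive, decreasing, radial minimal graph $F=O(r^{-1})$ which is vertical at $r=R_0$. Put $F_0=F(R_0)$. Since $\pm f-F$ cannot attain its maximum at $r=R_0$, the strong maximum principle gives $|f|\le F-F(R)$. The gradient bound is therefore independent of $R$, and we let $R\to\infty$. The derivatives of $f$ decay by rescaled interior estimates. The solution is unique by the maximum principle, so it depends continuously on $z$.
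\end{proof}

Take $B>F_0$ and write $(g,k)=[f,1,P]$, with the notation of Section \ref{secJang}; the norm $|k|$ still refers to $g$. Then $W^{-2}=1-v^2$, $\mathrm{II}=\operatorname{Hess}_gf/W$, and $\pi=WP\operatorname{diag}(W^{-2},1,1)$. Solving for $k-\mathrm{II}$ gives
\[
W\tr_{\bar g}(k-\mathrm{II})=-2c,\qquad W(k-\mathrm{II})(V,\cdot)=P(V)-2cV.
\]
Consequently $c=\tau\zeta(f)$, and
\begin{equation}\label{cfacts}
|\nabla c|\le\tau,\qquad |\Delta f|\le2|c|+\sqrt3|k|,\qquad c=0\ \text{ on }\{r\ge R_0\}.
\end{equation}
Moreover, the vector field $X=P(V)-cV$ satisfies
\begin{equation}\label{X}
\ip X\cdot=k(\nabla^gf/W,\cdot)-d\log W\qquad\text{on }\{|f|\le B\}.
\end{equation}

Let $u$ solve the linear problem
\begin{equation}\label{u}
\dv(\nabla u-2uX)=0,\qquad \ip{\nabla u-2uX}{\bar\nu}=0\ \text{ on }\partial M,\qquad u=1+O(r^{-q'}),
\end{equation}
where $\bar\nu$ is the inward $\bar g$-unit normal. Since $X=O(r^{-5})$, this problem is Fredholm of index zero. Its cokernel consists of decaying solutions of $\Delta w+2\ip X{\nabla w}=0$ with $\partial_{\bar\nu}w=0$, which vanish by the maximum principle. So $u$ exists, is unique, and forms a smooth family. To see that $u>0$, replace $X$ by $aX$ with $a\in[0,1]$. The solution is $1$ for $a=0$, and the strong maximum principle and the Hopf lemma exclude a first $a$ for which it has a zero.

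\begin{prop}\label{straight}
The family $(g,k)$ is homotopic in $\Dec$ to the umbilic family
\[
(\hat g,h\hat g),\qquad \hat g=u^{1/2}\bar g,\qquad h=-\Lambda\tau\zeta(f)u^{-1/4}.
\]
This family satisfies \eqref{umb}, and $R_{\hat g}\ge\epsilon_0u^{-1/2}$ on $\{r\le R_0,\ |f|<B\}$.
\end{prop}
\begin{proof}
Let $\psi$ be smooth, concave and nondecreasing, with $\psi(a)=a$ for $a\le\Lambda$ and $\psi(a)=2\Lambda$ for large $a$. For $t\ge0$ consider the data $[f,\sigma,P+\Gamma\bar g^{-1}]$, where
\[
\sigma=(1+tu)^{-1/2},\qquad \varphi(\sigma)=\psi(\sigma^{-1}-\sigma),\qquad \Gamma=\varphi c/\sigma .
\]
For $t=0$ this is $(g,k)$. Let $t>0$ and put $Y=y+(1-s)X$. Then $Y=-\frac12st(\nabla u-2uX)$, so \eqref{u} gives
\begin{equation}\label{Y}
\dv Y=2\ip yY,\qquad \ip Y{\bar\nu}=0\ \text{ on }\partial M.
\end{equation}
We estimate the quantity $\mathcal D$ of Corollary \ref{compare} for $|b|\le\sigma$, noting that $\kappa\ge1-\sigma$.

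\emph{Points where $\sigma^{-1}-\sigma\le\Lambda$.} Here $s\Gamma=(1-s)c$. Hence $\xi=(1-s)(P_1-ce_1)$, $y+v\xi=Y$, and
\[
b(\Gamma)=(s^{-1}-1)b(c)-2(c+\Gamma)\ip yb.
\]
By \eqref{Y}, the right side of \eqref{D} is exactly $E+(s^{-1}-1)b(c)$, with $E$ as in Lemma \ref{algebra}. Therefore
\[
\mathcal D\ge-(\sigma^{-1}-\sigma)|\nabla c|\ge-\kappa(\Lambda+2)|\nabla c|.
\]

\emph{Points where $\sigma^{-1}-\sigma>\Lambda$.} Here $\sigma<1/\Lambda$, $\Lambda\le\varphi\le2\Lambda$, and concavity gives $0\le-\sigma\varphi'\le\varphi\frac{1+s}{1-s}$. We have $y+v\xi=Y+\chi cV$, where $\chi(\sigma)=1-s-\sigma\varphi\in[0,1]$ and $\sigma\chi'$ is bounded by an absolute constant. Put $\eta=\varphi c$, so that $|c|\le|\eta|/\Lambda$. Let $\mathcal E$ denote an absolute multiple of $\Lambda^{-1}(|y|^2+|P_1|^2+\eta^2)$. By \eqref{cfacts} and \eqref{Y},
\begin{align*}
\dv Y&\ge2|y|^2-2|y||P_1|-\mathcal E,\\
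\dv(\chi cV)&\ge-|\nabla c|-\Lambda^{-1}|k|^2-\mathcal E,\\
b(\Gamma)+\tfrac32\Gamma\ip yb&=\sigma^{-1}\big(\varphi\, b(c)+(\sigma\varphi'+\tfrac12\varphi)c\ip yb\big)\\
&\ge-2\Lambda|\nabla c|-\tfrac12|y||\eta|-\mathcal E.
\end{align*}
The other terms of \eqref{D} add up to at least $-\frac14|y|^2+\frac34|P_1|^2+\frac34\eta^2-\mathcal E$. The form
\[
\tfrac74|y|^2-2|y||P_1|-\tfrac12|y||\eta|+\tfrac34|P_1|^2+\tfrac34\eta^2
\]
is positive definite, because $\frac74>\frac43+\frac1{12}$. It absorbs $\mathcal E$ if $\Lambda_0$ is large. Hence $\mathcal D\ge-3\Lambda|\nabla c|-\Lambda^{-1}|k|^2$, while $\kappa\ge\frac12$.

In both cases our choice of constants gives $\mathcal D\ge-\frac12\kappa\epsilon_0$ on $\{r\le R_0\}$ and $\mathcal D\ge0$ elsewhere. By \eqref{dual}, the densities $\mu_t,J_t$ of the new data satisfy
\begin{equation}\label{margin}
\mu_t-|J_t|\ge\tfrac12\sigma(\mu-|J|).
\end{equation}

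\emph{The boundary.} On $\partial M$ we have $c=c_0$ and $V=-v\bar\nu$, and we take $e_1=-\bar\nu$. The null normal $\sigma^{-1}\partial_t+\bar\nu$ equals $N_0(\sigma^{-1}+v)(n+\nu)$. Its expansion in $\mathbf g$ is $\bar H-\ip y{\bar\nu}$, where $\bar H=H/W$ is the mean curvature for $\bar g$. Also $\tr_{\partial M}(k-\mathrm{II})=-\pi(\nu,\nu)$. So $T_\sigma=N_0(\sigma^{-1}+v)\theta_t$ is given by
\[
T_\sigma=\bar H-\ip y{\bar\nu}-\sigma(1+\sigma v)(P_{11}+\Gamma).
\]
For $t=0$ this reads $T_1=W(1+v)\theta=\bar H-(1+v)P_{11}$, which implies
\[
\bar H-vP_{11}=W\theta-W(1-v)\tr_{\partial M}k\le\sqrt2|k|.
\]
By \eqref{Y}, $\ip y{\bar\nu}=(1-s)v(P_{11}-c_0)$. Therefore
\[
T_\sigma=\sigma T_1+(1-\sigma)(\bar H-vP_{11})+c_0\big((1-s)v-(1+\sigma v)\varphi\big).
\]
The last bracket equals $-\varphi$ in the first case above and is at most $1-\Lambda$ in the second. In both cases it is at most $-(1-\sigma)$. Since $c_0>2|k|$, it follows that $T_\sigma$ is negative, uniformly in $t$.

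\emph{The limit $t\to\infty$.} Let $\varepsilon=(1+t)^{-1/2}$. Multiply the metric by $\varepsilon$ and the second fundamental form by $\sqrt\varepsilon$. The result is
\[
\big[\varepsilon f,\ \tilde\sigma,\ \varepsilon P+\varphi(\varepsilon\tilde\sigma)\tilde\sigma^{-1}c\,\bar g^{-1}\big],\qquad \tilde\sigma=\big(\varepsilon^2+(1-\varepsilon^2)u\big)^{-1/2}.
\]
This is a continuous path in $\mathcal X$ for $\varepsilon\in[0,1]$, and it equals $(\hat g,h\hat g)$ at $\varepsilon=0$. After rescaling, \eqref{margin} holds with $\tilde\sigma$ in place of $\sigma$. This inequality and the bound on $T_\sigma$ pass to the limit and give the remaining assertions.
\end{proof}

\subsection{Separation}
A \emph{neck} of a metric is a finite, possibly empty union $\Sigma$ of disjoint spheres with a neighborhood $\Sigma\times(-\delta,\delta)$ on which the metric is PSC and has the form $N^2dt^2+\gamma$, with $N$ and $\gamma$ independent of $t$. The following is a version of a standard collar construction; compare \cite{MS}.

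\begin{lem}\label{round}
A PSC deformation supported arbitrarily close to a neck makes a neighborhood of each of its spheres isometric to the unit round cylinder $S^2\times[-4,4]$.
\end{lem}
\begin{proof}
Write $\gamma=e^{2w}\gamma_0$ with $\gamma_0$ unit round, and $N=e^{w'}$. The scalar curvature is $2e^{-2w}(1-\Delta_0(w+w')-|dw'|_0^2)$. It stays positive when $(w,w')$ is multiplied by a constant in $[0,1]$. Let $\chi(t)$ be a bump function with small support which equals $1$ near $0$. First multiply $dt$ by a function of $t$ which is a large constant on the support of $\chi$; this does not change the scalar curvature. Then multiply $(w,w')$ by $1-a\chi(t)$, for $a\in[0,1]$. The terms containing $t$-derivatives are as small as we wish.
\end{proof}

We also use the regularized minimum $\min^*(a,b)=a\chi(b/a)$. Here $\chi$ is smooth, concave and nondecreasing, with $\chi(x)=x$ for $x\le\frac12$ and $\chi(x)=1$ for $x\ge2$. Since $\min^*$ is concave, monotone and homogeneous, it takes two positive (strict) supersolutions of a Schr\"odinger operator to another one.

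\begin{lem}\label{neck}
There is a constant $A$, independent of $B$ and $z$, with the following property. For every $z$ and every open interval $I\subset(-B,-F_0)$ of length $A$, there are a regular value $a\in I$ of $f$ and a PSC deformation of $\hat g$ on $f^{-1}(I)$, with compact support, after which $\{f=a\}$ is a neck.
\end{lem}
\begin{proof}
Otherwise take counterexamples $(B_j,z_j,I_j)$ with $|I_j|\to\infty$. By Lemma \ref{jang}, the sets $f^{-1}(I_j)$ lie in a fixed compact subset of the interior of $M$, and $f$ solves Jang's equation on them. We use the local estimates for Jang graphs \cite[Propositions 1 and 2]{SY}, \cite{Ei}. Away from the ends of $I_j$, they give uniform bounds for the volume of the graph in unit balls, for its second fundamental form, and for $\bar\nabla\log W$. Schauder estimates bound all derivatives of the last two.

Choose subintervals of $I_j$, with midpoints $a_j$ and lengths tending to infinity, whose preimages have $g$-volume tending to zero. Since $\dvol_g=W^{-1}\dvol_{\bar g}$, we get $W^{-1}\to0$ wherever $f-a_j$ stays bounded. There $|\bar\nabla f|\to1$ and $\bar\nabla^2f\to0$. Pass to a subsequence so that $\{f=a_j\}$ has a fixed number of components. Around each of them, $(\bar g,f-a_j)$ subconverges smoothly to a cylinder $(\Sigma\times\R,\gamma+dt^2,t)$, with $\Sigma$ closed and orientable.

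By \eqref{X}, \eqref{u} and the Harnack inequality, all derivatives of $\log u$ are bounded. So suitable constant multiples of $u^{1/8}$ subconverge to a function $\psi>0$ on the cylinder. By Proposition \ref{straight},
\[
-8\Delta\psi+R_\gamma\psi\ge\epsilon_0\psi,\qquad|\nabla\log\psi|\le C.
\]
Let $\psi_0>0$ be the first eigenfunction of $-8\Delta_\gamma+R_\gamma$, with eigenvalue $\lambda$. The function $\phi(t)=\int_\Sigma(\psi(\cdot,t)+\psi(\cdot,-t))\psi_0$ is positive and even, and $8\phi''\le(\lambda-\epsilon_0)\phi$ on $\R$. This forces $\lambda\ge\epsilon_0$. Hence $\int_\Sigma R_\gamma>0$, and $\Sigma$ is a sphere. It also gives $\phi\le\phi(0)\cosh\omega t$, where $8\omega^2=\lambda-\epsilon_0$, and so $\psi\le Ce^{\omega|t|}$.

Choose $F(t)\ge1$ with $F=1$ on $[-1,1]$, $8F''<\lambda F$ and $Fe^{-\omega|t|}\to\infty$. For small $\delta$, the function $\min^*(\psi,\delta F\psi_0)$ is a strict supersolution of $-8\Delta+R_\gamma$. It equals $\delta\psi_0$ for $|t|\le1$ and $\psi$ for large $|t|$. Interpolating linearly from $\psi$ gives a compactly supported PSC deformation of $\psi^4(\gamma+dt^2)$ which creates a neck at $t=0$.

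For large $j$, a small PSC perturbation makes a constant multiple of $\hat g$ equal to $\psi^4(\gamma+dt^2)$ on the support of this deformation. Doing so for each component contradicts the choice of the counterexamples.
\end{proof}

From now on $A'=F_0+(\dim Z+1)A$ and $B>A'$. Two domains are \emph{comparable} if they are equal or one lies in the interior of the other.

\begin{prop}\label{separate}
After a homotopy of $\hat g$ which preserves \eqref{umb}, there are a finite open cover $\{Z_j\}$ of $Z$ and domains $\Omega_j$ such that for $z\in Z_j$:
\begin{enumerate}[(i)]
\item $\partial\Omega_j$ is a neck near which $h=0$ and the metric does not depend on $z$,
\item $\{f\le-A'\}\subset\Omega_j\subset\{f<0\}$, so that $h\ge0$ on $\Omega_j$ and $h\le0$ off $\Omega_j$,
\item if also $z\in Z_i$, then $\Omega_i$ and $\Omega_j$ are comparable.
\end{enumerate}
The nonempty $\Omega_j$ are pairwise distinct.
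\end{prop}
\begin{proof}
Choose $\dim Z+1$ disjoint open intervals of length $A$ in $(-A',-F_0)$. For each $z_0$ and each of these intervals $I$, Lemma \ref{neck} gives a deformation and a domain $\Omega=\{f_{z_0}\le a\}$. For $z$ near $z_0$, the support of the deformation lies in $f_z^{-1}(I)$, where $h=0$, and
\[
\{f_z\le\inf I\}\subset\Omega\subset\{f_z<\sup I\}.
\]
For such $z$ we can first perturb $\hat g_z$ to agree with $\hat g_{z_0}$ near that support and near $\partial\Omega$, and then follow the deformation.

Refine these neighborhoods to a finite open cover which splits into $\dim Z+1$ collections of pairwise disjoint sets, and use a different interval for each collection. Let $\{Z_j\}$ be a shrinking of this cover. Run each deformation for a time which is cut off in $z$ and is complete on $Z_j$. For a given $z$ the deformations have disjoint supports, and (i)--(iii) follow. Sliding the boundaries along the necks makes the nonempty domains distinct.
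\end{proof}

We can also create necks on the ends, arbitrarily far out. There $h=0$ and $\hat g=U^4g_E+O(r^{-q'})$, and we cut off the error as in Lemma \ref{standard}. Let $U_1$ be a decreasing radial superharmonic function with the following properties. It equals $Cr^{-1/2}$ on an annulus across which it drops from above $2U$ to below $\frac12$. For large $r$ it equals $C_1+C_2/r$ with $C_1>0$. Beyond the inner radius of the annulus, interpolate linearly from $U$ to $\min^*(U,U_1)$, and rescale all the data by a constant so as to remain in $\mathcal X$. We suppress this constant. The result contains a cylinder on each end, to which we apply Lemma \ref{round}.

Each end now contains a fixed unit cylinder $S^2\times[-4,4]$, which we call an \emph{outer collar}. Let $M'$ be the compact part of $M$ cut off by the central spheres of the outer collars. The data outside $M'$ do not depend on $z$, and \eqref{umb} holds on $M'$.

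\subsection{Contraction}
Collapsing the complement of $K_i$ gives a map $M\to\hat K_i$. Since $\hat K_i$ is aspherical, its restriction to a domain $\Omega$ extends over $\hat\Omega$, uniquely up to homotopy. Let $\deg_i\Omega$ be the degree of the extension. It is additive when domains are glued along boundary spheres. The \emph{type} of $\Omega$ is $\{i:\deg_i\Omega\ne0\}$. For $S\subset\{1,\dots,m\}$, let $\mathcal P_S$ be the simplicial complex whose simplices are the finite sets of pairwise comparable domains of type $S$. The next proof uses surgery on spheres, in the spirit of Hatcher \cite{Ha}.

\begin{lem}\label{spheres}
\begin{enumerate}[(i)]
\item Two comparable domains have the same type if and only if the region between them, capped off, admits a PSC metric.
\item $\mathcal P_S$ is contractible.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathcal L$ be a finite set of domains. After enlarging them slightly, their boundaries are transverse to the spheres $\partial K_i$. Choose a point on each $\partial K_i$ off these boundaries. Each circle of intersection bounds a disc in $\partial K_i$ which misses that point. Let $D$ be a minimal such disc, with $\partial D\subset\partial\Omega$. Its interior misses $\partial\Omega$, and $D$ misses the boundary of every other member of $\mathcal L$ comparable with $\Omega$.

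Form $\Omega^*$ by adding a thin regular neighborhood of $\partial\Omega\cup D$ to $\Omega$ if $D$ lies outside $\Omega$, and by removing it otherwise. Then $\Omega^*$ is a domain with fewer circles of intersection. It differs from $\Omega$ by punctured $3$-spheres, so it has the same degrees and aspherical summands. It is comparable with $\Omega$ and with each member comparable with $\Omega$. So replacing $\Omega$ by $\Omega^*$ changes a simplicial map with vertices in $\mathcal L$ only by a homotopy. Repeating this, we may assume that all boundaries miss the $\partial K_i$.

Since $\hat K_i$ is irreducible, $\partial\Omega$ now cuts $K_i$ into one punctured copy of $\hat K_i$ and some punctured spheres. We have $\deg_i\Omega=1$ if that copy lies in $\Omega$, and $\deg_i\Omega=0$ otherwise. Hence $\hat\Omega$ has exactly $\sum_i\deg_i\Omega$ aspherical summands. Now (i) follows from additivity and Theorem \ref{known}(i).

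For (ii), let $\mathcal L$ be the set of vertices in the image of a simplicial map from a sphere to $\mathcal P_S$. Put $K_S=\bigcup_{i\in S}K_i$. Let $\Omega^-$ be $\Omega\cap K_S$ with a thin collar removed, the collar being thinner for larger $\Omega$. The map $\Omega\mapsto\Omega^-$ preserves the type and the order, and $\Omega^-$ lies in the interiors of both $\Omega$ and $K_S$. Pointwise comparable order preserving maps are homotopic, so our map is homotopic to the constant $K_S$.
\end{proof}

Suppose that a domain $\Omega\subset M'$ is given a two-sided collar $\partial\Omega\times[-4,4]$, disjoint from $\partial M$ and the outer collars, with each boundary sphere identified with $S^2$. Let $\mathcal C(\Omega)$ be the space of smooth pairs $(g,h)$ on $M'$ satisfying \eqref{umb} such that
\begin{itemize}
\item on this collar and on the outer collars, $g$ is the unit cylinder, and $h=0$ where the collar coordinate lies in $[-1,1]$,
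\item $h\ge0$ on $\Omega$ and $h\le0$ off $\Omega$.
\end{itemize}
Attaching the fixed ends maps $\mathcal C(\Omega)$ continuously to $\Dec$.

\begin{lem}\label{carrier}
If $\Omega_0\subset\dots\subset\Omega_j$ have the same type and disjoint collars, then $\bigcap_i\mathcal C(\Omega_i)$ is nonempty and weakly contractible.
\end{lem}
\begin{proof}
The space is a product over the regions into which the $\partial\Omega_i$ cut $M'$. Between $\Omega_i$ and $\Omega_{i+1}$ we have $h=0$, so the factor consists of the PSC metrics with prescribed cylindrical collars. After attaching torpedoes, it is nonempty and weakly contractible by Lemma \ref{spheres}(i) and Theorem \ref{known}.

Consider the factor belonging to $\Omega_0$, where $h\ge0$. On the collar, \eqref{umb} is equivalent to
\begin{equation}\label{arctan}
|d\arctan(\sqrt3h)|<\sqrt3/2.
\end{equation}
Let $\chi$ be a function with values in $[0,1]$ and $|d\chi|\le\frac12$ which vanishes on the central part of the collar and equals $1$ off the collar. Define $h_\lambda$ by
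\[
\arctan(\sqrt3h_\lambda)=\chi\arctan(\sqrt3\lambda).
\]
It satisfies \eqref{arctan} for all $\lambda\ge0$. So $(g,h_\lambda)$ lies in the factor for every $g$ with the prescribed collar, once $\lambda$ is large.

Given a compact family $(g,h)$, choose $\lambda$ so that $R+6(\lambda-1)^2>0$ along the linear paths from the metrics $g$ to a fixed one. Let $\max_\delta$ be the usual regularized maximum: it dominates both arguments, its gradient is a convex combination of theirs, and it equals the maximum when they differ by at least $\delta$. For small $\delta$, the homotopy $\max_\delta(h,h_a-\delta)$, $a\in[0,\lambda]$, starts at $h$ and preserves all the conditions. It ends at a function which equals $\lambda-\delta$ off the collar, if $\lambda>\sup h+1$. Now contract the metrics linearly. Finally contract the functions, linearly in the variable $\arctan(\sqrt3h)$.

The factor outside $\Omega_j$ is treated in the same way, with $-h$ in place of $h$. The condition $H+2h<0$ is preserved when $-h$ increases, and it holds along the paths of metrics if $\lambda$ is large.
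\end{proof}

\begin{prop}\label{decthm}
$\Dec$ has exactly $2^m$ path components, and each is weakly contractible.
\end{prop}
\begin{proof}
Given a family in $\Dec$, apply Lemma \ref{standard} and Propositions \ref{straight} and \ref{separate}. For $z\in Z_i\cap Z_j$, the region between $\Omega_i$ and $\Omega_j$ has $h=0$, so it is PSC, and it is bounded by necks. By Lemmas \ref{round} and \ref{spheres}(i), the two domains have the same type. So the construction assigns a locally constant type to the points of $Z$.

\emph{If $Z$ is a sphere and the type is a constant $S$, the family is null-homotopic.} Triangulate $Z$ so that the closed star of each vertex $e$ lies in some $Z_j$, and put $\Omega(e)=\Omega_j$. This is a simplicial map to $\mathcal P_S$. By Lemma \ref{spheres}(ii) and relative simplicial approximation, it extends over a triangulated ball $Z'$ with boundary $Z$. Only finitely many domains occur. Give them collars so thin that distinct comparable domains have disjoint collars. For the $\Omega_j$ we use the collars produced by Lemma \ref{round}, applied with a cutoff in $z$. Then create outer collars beyond all these domains. The family now maps the star of each vertex $e\in Z$ into $\mathcal C(\Omega(e))$.

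A simplex of the barycentric subdivision of $Z'$ is a flag $\Delta_0\subset\dots\subset\Delta_j$. Assign to it the space $\bigcap_{e\in\Delta_0}\mathcal C(\Omega(e))$. Its faces are assigned subspaces of this space, and each simplex in $Z$ is mapped into its assigned space. By Lemma \ref{carrier} the family extends over $Z'$, one skeleton at a time.

It follows that all components are weakly contractible, and it remains to count them. For each $S$, let $\Omega$ be a regular neighborhood of $K_S$, with collar disjoint from slightly larger copies $K_i^+$ of the $K_i$. Let $x_S\in\mathcal C(\Omega)$ have $h=h_\lambda$ on $\Omega$ and $h=-h_\lambda$ off $\Omega$, where $\lambda$ is chosen large after the metric is fixed.

\emph{If $x_z=x_S$, then $z$ is assigned the type $S$, provided the homotopy of Lemma \ref{standard} is small and $B$ is large.} Fix a function $F$ on $K_i^+$ which is smooth in the interior and equals $-\operatorname{dist}(\cdot,\partial K_i^+)^{1/2}$ near the boundary. Its graph is a smooth compact hypersurface with boundary, and so has bounded mean curvature. If $i\in S$, the trace of $k$ on it is at least $2\lambda$. So $\cJ(F)<0$ for large $\lambda$, and this persists under perturbations of $(g,k)$ which are small in $C^1\times C^0$.

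The maximum of $f-F$ on $K_i^+$ is attained in the interior. There $2\tau\zeta(f)\le\cJ(F)<0$, so $f<-B$. Thus $f\le-B+\operatorname{osc}F\le-A'$ on $K_i$, for large $B$. Symmetrically, $f\ge B-\operatorname{osc}F>0$ on $K_i$ if $i\notin S$. By Proposition \ref{separate}(ii), the domains at $z$ contain the $K_i$ with $i\in S$ and miss the others. This proves the claim.

Taking $Z=[0,1]$, we see that $x_S$ and $x_{S'}$ lie in different components if $S\neq S'$. Given any $x\in\Dec$, take the finite family consisting of $x$ and all the $x_S$. Then $x$ is assigned some type $S$, and the first claim, applied to the $0$-sphere $\{x,x_S\}$, joins $x$ to $x_S$.
\end{proof}

\subsection{Oscillation}
Gravitational waves of high frequency act like null dust; see Burnett \cite{Bu} and, for the constraint equations with small data, Touati \cite{To}. We add such waves one at a time, as in Nash's construction of $C^1$ isometric embeddings.

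\begin{lem}\label{wave}
Let $(g,k)$ be a smooth family, $\phi$ a coordinate function on an interior ball, $\xi=d\phi$, and $a$ a smooth family of functions supported in a compact subset of the ball. There are smooth families $(g_\lambda,k_\lambda)$, equal to $(g,k)$ off the support of $a$, such that as $\lambda\to\infty$:
\begin{enumerate}[(i)]
\item $g_\lambda\to g$ and $(\mu_\lambda,J_\lambda)\to(\mu,J)-a^2|\xi|(|\xi|,\xi)$ uniformly,
\item $\partial(g_\lambda-g)$ and $k_\lambda-k$ tend weakly to zero and are bounded by $C+o(1)$, where $C$ depends only on $\phi$ and on bounds for $|a|$, $|g|$ and $|g^{-1}|$.
\end{enumerate}
\end{lem}
\begin{proof}
Complete $\xi/|\xi|$ to an orthonormal coframe by $\omega_2,\omega_3$, and put $\gamma=2a(\omega_2^2-\omega_3^2)$. Consider
\[
g+\lambda^{-1}\gamma\cos\lambda\phi,\qquad k-\tfrac12|\xi|\gamma\sin\lambda\phi .
\]
Since $\tr\gamma=0$ and $\gamma(\nabla\phi)=0$, the terms of order $\lambda$ in $\mu$ and $J$ vanish. Up to $O(\lambda^{-1})$, the change in $(\mu,J)$ is a trigonometric polynomial in $\lambda\phi$ with smooth coefficients. The terms linear in $\gamma$ have mean zero.

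The quadratic terms are the same as for constant $g,\xi,\gamma$ and $k=0$. In that case let $\mathbf A$, $\mathbf H$ and $\nu$ be the second fundamental form, mean curvature and normal of the level sets of $\phi$. The new $k$ equals $\mathbf A$, and
\[
\mu=J(\nu)=-\partial_\nu\mathbf H-|\mathbf A|^2,
\]
while the other components of $J$ vanish. To leading order the mean of this expression is $-\frac18|\xi|^2|\gamma|^2=-a^2|\xi|^2$.

It remains to remove the terms of mean zero. Adding $\lambda^{-2}w(x,\lambda\phi)g$ to the metric and $\lambda^{-1}T(x,\lambda\phi)$ to $k$ changes $(\mu,J)$ by
\[
\big(-|\xi|^2w'',\ T'(\nabla\phi)-(\tr T')\xi\big)+O(\lambda^{-1}),
\]
where primes are derivatives in the last variable. The map $T\mapsto T(\nabla\phi)-(\tr T)\xi$ is onto. So suitable trigonometric polynomials $w$ and $T$ cancel those terms.
\end{proof}

\begin{prop}\label{hprinciple}
The inclusion $\Vac\subset\Dec$ is a weak homotopy equivalence.
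\end{prop}
\begin{proof}
Let $\mathcal M_0=\Dec\cap\{\theta=0\}$ and let $Z$ be a disc of any dimension. For each of the pairs $(\Dec,\mathcal M_0)$ and $(\mathcal M_0,\Vac)$, we deform a given map from $(Z,\partial Z)$, through maps of pairs, into the smaller space.

\emph{The pair $(\Dec,\mathcal M_0)$.} Apply Lemma \ref{correct} with $x'$ smooth and $\eta$ a mollification of $\Phi(x)$ plus a small multiple of $(r^{-2-q},0,0)$. So we may assume that the family is smooth with $\mu>|J|$. Extend $\theta$ constantly along the normal geodesics, and put $w=\frac12\theta\delta\chi(d/\delta)$. Here $d$ is the distance to $\partial M$, and $\chi$ is smooth with $\chi'(0)=-1$, $\chi=0$ on $[1,\infty)$ and $\chi''$ nonincreasing, so that $|\chi'|\le\chi''$. For $t\in[0,1]$, the data $x^{tw,0}$ have expansion $e^{-tw}(1-t)\theta$, and by \eqref{N}
\[
e^{2tw}(\mu_t-|J_t|)\ge\mu-|J|+t|\theta|\chi''(\delta^{-1}-C)-C\delta\qquad\text{on }\{d\le\delta\}.
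\]
This is positive for small $\delta$. The homotopy is constant over $\partial Z$ and ends in $\mathcal M_0$.

\emph{The pair $(\mathcal M_0,\Vac)$.} Lemma \ref{correct} only requires closeness in the norms with $\ell=2$. So we may assume that $x$ is smooth and
\[
(\mu,J)=\psi(z)^2\chi^2(\mu_0,J_0),\qquad \mu_0>|J_0|,
\]
where $(\mu_0,J_0)$ is smooth, $\chi$ is a cutoff with compact support in the interior of $M$, and $\psi$ vanishes on $\partial Z$.

A timelike vector is a positive combination of four linearly independent null vectors. Hence, near each point of $Z\times\operatorname{supp}\chi$, the pair $(\mu_0,J_0)$ is a combination of four pairs $|d\phi|(|d\phi|,d\phi)$ with smooth positive coefficients. A partition of unity by squares gives a finite sum
\[
(\mu,J)=\sum_ia_i^2|d\phi_i|(|d\phi_i|,d\phi_i),
\]
with $a_i,\phi_i$ as in Lemma \ref{wave} and $a_i=0$ over $\partial Z$. For $t\in[0,1]$, apply that lemma successively with the amplitudes $ta_i$, choosing each frequency much larger than the previous ones. We obtain a sequence of smooth families $x^j=(g^j,k^j)$ over $Z\times[0,1]$ with the following properties, where $\eta=(1-t^2)\Phi(x)$:
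\begin{itemize}
\item $x^j=x$ off a fixed compact subset of the interior, and everywhere if $t=0$ or $z\in\partial Z$,
\item $g^j\to g$ and $\Phi(x^j)\to\eta$ uniformly,
\item $(\partial g^j,k^j)$ is bounded and tends weakly to $(\partial g,k)$, uniformly in $(z,t)$.
\end{itemize}

We now correct $x^j$ to an exact solution of $\Phi=\eta$. Let $L$ and $Q$ be given by Lemma \ref{onto} for $(x,\eta)$, with the variations $\dot x$ supported away from the waves. By \eqref{F} and \eqref{N}, the maps $F_{x^j,\eta}$ have uniformly bounded first and second derivatives near $0$, and $F_{x^j,\eta}(0)\to0$. Their linearizations $L^j$ satisfy
\[
(L^j-L)(w,\alpha,\dot x)=b^j*\partial(w,\alpha)+o(1)\|(w,\alpha)\|,
\]
where the $b^j$ are bounded, have a fixed compact support, and tend weakly to zero. So $L^jQ$ is the identity plus a compact and a small operator, and has index zero.

We claim that $L^jQ$ is uniformly bounded below for large $j$. Otherwise there are convergent parameters and unit vectors $\upsilon_j\rightharpoonup\upsilon$ with $L^jQ\upsilon_j\to0$. The sequence $Q\upsilon_j$ converges in $C^1_{\mathrm{loc}}$, so $(L^j-L)Q\upsilon_j\rightharpoonup0$, and hence $\upsilon=0$. But then $(L^j-L)Q\upsilon_j\to0$ in norm, so $\upsilon_j\to0$, a contradiction.

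For one large $j$, the contraction principle therefore gives a unique small zero of $F_{x^j,\eta}\circ Q$. It vanishes if $t=0$ or $z\in\partial Z$, and by elliptic regularity it is continuous in $(z,t)$ with values in $W^{\ell,p}_\rho$. The resulting homotopy has $\Phi=(1-t^2)\Phi(x)$. It stays in $\mathcal M_0$ and ends in $\Vac$.
\end{proof}

\subsection{Proof of Main Theorems}
\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{onto} with $\eta=\Phi(x)$, together with elliptic regularity, shows that $D\Phi$ has a bounded right inverse at every $x\in\mathcal X$. So $\Phi$ is locally equivalent to a linear projection. Hence every point of $\Vac$ or $\Dec$ has a neighborhood homeomorphic to a convex subset of a Banach space. A metrizable space with this property is an absolute neighborhood retract, and a weak homotopy equivalence between such spaces is a homotopy equivalence \cite[Theorems 5 and 15]{Pa}. The theorem now follows from Propositions \ref{decthm} and \ref{hprinciple}.
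\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Alexander's theorem every smooth sphere in $\R^3$ bounds a ball. So $m=0$.
\end{proof}

\end{document}
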